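\documentclass[12pt,oneside]{amsproc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\Ro}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\newcounter{stmcounter}[section]
\renewcommand{\thestmcounter}{\thesection.\arabic{stmcounter}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[stmcounter]{Theorem}
\newtheorem{prop}[stmcounter]{Proposition}
\newtheorem{lem}[stmcounter]{Lemma}
\newtheorem{cor}[stmcounter]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[stmcounter]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[stmcounter]{Remark}
\newtheorem{con}[stmcounter]{Construction}

\begin{document}

\title{Torus actions of maximal rank on analytic manifolds of nonnegative curvature}
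\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a $k$-torus act effectively and isometrically on a closed simply connected $n$-manifold of nonnegative sectional curvature. The maximal symmetry rank conjecture says that $k\leqslant 2n/3$, and that for $k=\lfloor 2n/3\rfloor$ the manifold is a linear quotient of a product of spheres. We prove the conjecture in all dimensions for real analytic metrics. The main case is the classification for $n=3j+1$. In these dimensions the extremal rank is also attained, on manifolds with infinite fundamental group, by reductions of locally standard actions whose orbit space is a sphere. We show that for $n\geqslant 10$ an action of extremal rank locally admits a parallel vector field, as these examples do, or has a reducible orbit space. This local statement holds for all smooth metrics.
\end{abstract}

\maketitle

\section{Introduction}

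The symmetry rank of a Riemannian manifold is the largest dimension of a torus acting on it effectively by isometries. For closed $n$-manifolds of positive sectional curvature, Grove--Searle \cite{GS} found the maximal value $\lfloor (n+1)/2\rfloor$ and all the manifolds which attain it. In nonnegative curvature larger values occur, as products of 3-spheres show. The \emph{maximal symmetry rank conjecture} was posed by Galaz-Garc\'{\i}a--Searle \cite{GGS} and sharpened by Escher--Searle \cite{ES}, see also \cite[Problem 6.4]{Se}. It states that the symmetry rank of a closed simply connected nonnegatively curved $n$-manifold is at most $\lfloor 2n/3\rfloor$, and that in the case of equality the manifold is equivariantly diffeomorphic to the quotient of a product of spheres by a free linear torus action.

An action is called isotropy-maximal if the dimension of some stabilizer equals the dimension of the orbit space. Extending the work of Wiemeler \cite{Wie} on torus manifolds, Escher--Searle proved the conjecture for such actions, and for actions whose largest stabilizer is one dimension smaller (see also \cite{DES}). With no assumption on stabilizers they proved the conjecture for $n\leqslant 9$ and the bound for $n\leqslant 12$. The conjecture also holds for rationally elliptic manifolds \cite{GKR,ES}. The arguments for isotropy-maximal actions start from the boundary of the orbit space, because the distance to the boundary is a concave function. The difficulty in general is to prove that there is a boundary at all.

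Actions with no such boundary were studied by Ayzenberg \cite{Ayz}. He observed that the orbit space of a complexity one representation in general position is a Euclidean space. In particular, if a quasitoric action is restricted to a generic subtorus of codimension one, then the boundary disappears and the orbit space becomes a sphere. Such an action has no section, and it is described by the weights along the non-free orbits together with the Euler class of the free part.

This construction singles out the hardest case of the conjecture. Applied to $(S^3)^j\times S^1$, it gives nonnegatively curved manifolds of dimension $n=3j+1$ with actions of rank exactly $\lfloor 2n/3\rfloor$ whose orbit space is a sphere, see Construction \ref{conReduction}. Therefore in these dimensions no inequality between rank and dimension can produce a boundary. One has to recognize these examples and exclude them by their fundamental group.

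In this paper we do so. We work with the orbit space, the weights and the Euler class, which also appear in \cite{Ayz}. Our metric characteristic data consist of the second fundamental form of the orbits and the curvature form of the free part. Theorem \ref{thmLocal} describes these data locally for actions of extremal rank. As a consequence we prove the conjecture in all dimensions for real analytic metrics, see Theorem \ref{thmMain}. For $n=3j+1$ this means that a manifold of maximal symmetry rank is one of the following.
\begin{enumerate}
\item $S^4\times (S^3)^{j-1}$ or $S^7\times (S^3)^{j-2}$.
\item $S^5\times S^5\times (S^3)^{j-3}$.
\item A quotient of $S^5\times (S^3)^{j-1}$ by a free linear circle action.
\item A quotient of $(S^3)^{j+1}$ by a free linear action of a 2-torus.
\end{enumerate}
To our knowledge this is new for every $j\geqslant 3$. The class of analytic metrics contains all Einstein metrics \cite{DK}. We do not prove the conjecture for metrics which are merely smooth. Analyticity is used only in Section \ref{secGlobal}, to extend parallel objects from an open set to the whole manifold.

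The linear algebra in our argument has its origin in the theory of submanifolds with nonpositive extrinsic curvature. We use a lemma of \={O}tsuki \cite{Ot}, the regular elements of Moore \cite{Mo}, the nullity estimate of Florit \cite{Fl}, and the description of its equality case by Florit--Zheng \cite{FZ}. We include the proofs, since we have to go two steps beyond the equality case. The idea of applying the Gauss equation to torus orbits is due to Wilking, who used it in positive curvature, see \cite{Mou}.

\section{Actions of small defect}\label{secDefect}

Throughout the paper a torus $T$ of dimension $k$, with Lie algebra $\ft$, acts effectively and isometrically on a connected Riemannian $n$-manifold $M$ of nonnegative sectional curvature. The orbit space is denoted $B=M/T$, and $m=n-k$ is its dimension.

\begin{defin}
The \emph{defect} of the action is $\delta=2n-3k=2m-k$. A \emph{facet} is a connected component of codimension $2$ of the fixed point set of a circle subgroup.
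\end{defin}

We have $k\geqslant\lfloor 2n/3\rfloor$ if and only if $\delta\leqslant 2$. The case $\delta=2$ corresponds to $n\equiv 1\pmod 3$.

\begin{rem}\label{remComplexity}
Let $S$ be the identity component of a stabilizer, with $\dim S=\kappa\geqslant 1$. Let $2s$ be the codimension of a component of its fixed point set. The torus $S$ acts effectively on the normal space $\Co^s$, so the complexity $s-\kappa$ of this representation is nonnegative. If the complexity is zero, the representation is standard and there is a facet. Therefore for an action without facets we always have $s\geqslant\kappa+1\geqslant 2$.
\end{rem}

\begin{con}\label{conReduction}
Let $j\geqslant 2$. The torus $G=T^{2j+1}$ acts on $X=(S^3)^j\times S^1$ by rotating the complex coordinates, and $X/G$ is the cube $I^j$. Let $T\subset G$ be the kernel of a primitive character which is nontrivial on every coordinate circle. The action of $T$ has defect $2$ and has no facets. The slice representation at a minimal orbit has complexity one and is in general position. The argument of \cite[Section 5]{Ayz} shows that $X/T$ is obtained from $I^j\times S^1$ by collapsing the circles over $\partial I^j$. Hence $X/T\cong S^{j+1}$. For the product metric, $X$ has a parallel vector field, but this field does not belong to $\ft$.
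\end{con}

\begin{thm}\label{thmMain}
Let $M$ be closed and simply connected, and let the metric be real analytic. If $k\geqslant\lfloor 2n/3\rfloor$, then $k=\lfloor 2n/3\rfloor$ and the action is isotropy-maximal. Moreover, $M$ is equivariantly diffeomorphic to the quotient of a product of spheres of dimensions at least $3$ by a free linear torus action.
\end{thm}

The explicit list of these quotients, quoted in the introduction, is taken from \cite[Section 1]{DES}. In the proof we use the following known facts about closed simply connected $M$.
\begin{itemize}
\item[(A)] If the action is isotropy-maximal, then $M$ is equivariantly diffeomorphic to a quotient as in Theorem \ref{thmMain}. See \cite[Theorem A]{ES}, and \cite[Section 2]{DES} for a correction to its proof.
\item[(B)] If $n\leqslant 9$ and $k=\lfloor 2n/3\rfloor$, then the action is isotropy-maximal \cite{ES}.
\item[(C)] The fundamental group of a facet is cyclic. This follows from the disc bundle decomposition of Spindeler \cite{Sp}, see \cite[Section 2]{DES}.
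\end{itemize}

\section{Metric characteristic data}\label{secData}

We write $R(X,Y,Z,U)=\la R(X,Y)Z,U\ra$ and $K(X,Y)=R(X,Y,Y,X)\geqslant 0$.

\begin{rem}\label{remFlat}
For fixed $Y$ the quadratic form $K(\cdot,Y)$ is nonnegative. So its zeros form a linear subspace, and $K(X,Y)=0$ implies $R(X,Y)Y=R(X,Y)X=0$. If $K(X,Y)=0$ for all $X$, then $R(X,Y,Z,U)$ is alternating in $X,Z,U$, and it vanishes by the Bianchi identity.
\end{rem}

Let $M^\circ$ be the set of points with finite stabilizers. We identify elements of $\ft$ with their Killing fields. Over $M^\circ$ we have an orthogonal decomposition $TM=\ft\oplus H$, where $H$ has rank $m$. For $x\in\ft$ put $D_x=\nabla x$. This endomorphism is skew-symmetric, and $\nabla_XD_x=R(X,x)$. For an invariant vector field $Y$ we have $\nabla_xY=D_xY$.

The map $x\mapsto D_x$ has two components.
\begin{itemize}
\item The second fundamental form of the orbits,
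\[
\beta(x,y)=D_xy=D_yx=-\tfrac12\operatorname{grad}\la x,y\ra\in H .
\]
It records how the orbits shrink towards the non-free part.
\item The form $\la D_xX,Y\ra$ on $H$. Up to a factor, it is the curvature of the principal connection $H$, paired with $x$. This curvature represents the real Euler class of the free part.
\end{itemize}
Put $h_{x,y}(X,Y)=\la\nabla_X\beta(x,y),Y\ra$. This is a multiple of the Hessian of $\la x,y\ra$, so it is symmetric in $X,Y$.

\begin{lem}
For $x,y\in\ft$ and any tangent vectors $X,Y$ we have
\begin{align}
R(x,y)y&=D_x\beta(y,y)-D_y\beta(x,y),\label{eqCodazzi}\\
K(x,y)&=|\beta(x,y)|^2-\la\beta(x,x),\beta(y,y)\ra,\label{eqGauss}\\
R(X,x,y,Y)&=h_{x,y}(X,Y)+\la D_yX,D_xY\ra.\label{eqHess}
\end{align}
\end{lem}

\begin{proof}
The first formula is the definition of $R$, since $[x,y]=0$ and $\beta$ is invariant. Pairing it with $x$ gives the second. The third follows from $\nabla_X(D_xy)=R(X,x)y+D_xD_yX$.
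\end{proof}

We will also let $x,y$ be invariant functions with values in $\ft$, with derivatives $Xx$, $Xy$. The symbols $D_x$ and $h_{x,y}$ then refer to the Killing fields given by the values of these functions at the point in question. If $Y$ is a vector field and $\la\beta(x,y),Y\ra$ vanishes identically, then
\begin{equation}\label{eqDiff}
h_{x,y}(X,Y)+\la\beta(Xx,y)+\beta(x,Xy),Y\ra+\la\beta(x,y),\nabla_XY\ra=0 .
\end{equation}

\section{Admissible forms}\label{secForms}

In this section $V$ is a real vector space of dimension $k$, $W$ is a Euclidean space of dimension $m$, and $\beta\colon V\times V\to W$ is a symmetric bilinear map. For linear forms $u,v$ we write $uv$ for their symmetric product. A scalar symmetric form which vanishes on the hyperplane $\ker u$ equals $uv$ for some $v$.

\begin{defin}
The form $\beta$ is \emph{admissible} if the right hand side $K(x,y)$ of \eqref{eqGauss} is always nonnegative. It is \emph{reduced} if its null space $\{x\mid\beta(x,V)=0\}$ is zero. The \emph{defect} of a reduced form is $\delta=2m-k$.

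A vector $\xi$ is \emph{asymptotic} if $\beta(\xi,\xi)=0$, and a subspace is asymptotic if $\beta$ vanishes on it. For an asymptotic vector $\xi$ we use the following notation.
\begin{itemize}
\item $\rk\xi$ is the rank of $\beta(\xi,\cdot)$. We call $\xi$ \emph{full} if $\rk\xi=m$.
\item $V_\xi$ is the kernel of $\beta(\xi,\cdot)$.
\item $W_\xi$ is the span of $\beta(V_\xi,V_\xi)$.
\item $A_\xi$ is the null space of the restriction of $\beta$ to $V_\xi$. It contains $\xi$.
\end{itemize}
\end{defin}

\begin{lem}\label{lemBasic}
Let $\beta$ be admissible and let $\xi$ be asymptotic.
\begin{enumerate}
\item If $k>m$, then there is a nonzero asymptotic vector.
\item $\beta(A_\xi,V)$ is orthogonal to $W_\xi$.
\item For $y\in V_\xi$ and $x,z\in V$ we have
\begin{equation}\label{eqSecond}
|\beta(\xi,z)+\beta(y,x)|^2-4\la\beta(\xi,x),\beta(y,z)\ra\geqslant\la\beta(x,x),\beta(y,y)\ra .
\end{equation}
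\item If $\xi'\in V_\xi$ is asymptotic and $\eps\neq0$ is small, then $\xi+\eps\xi'$ is asymptotic and $V_{\xi+\eps\xi'}=V_\xi\cap V_{\xi'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $m$ components of $\beta$ have a common complex zero $x+iy\neq0$. Then $\beta(x,x)=\beta(y,y)$ and $\beta(x,y)=0$. Now $K(x,y)\geqslant0$ gives $\beta(x,x)=0$.

(2) and (3). For $\eta\in A_\xi$ and $y\in V_\xi$ the nonnegative polynomial $K(\eta+tx,y+tz)$ vanishes at $t=0$. Its linear coefficient is $-2\la\beta(\eta,x),\beta(y,y)\ra$, which must be zero. For $\eta=\xi$, nonnegativity of the quadratic coefficient is \eqref{eqSecond}.

(4) The inclusion $\supset$ is clear. Let $C$ be a complement to $V_\xi$, and consider the map
\[
(c,v)\mapsto\beta(\xi+\eps\xi',c+v/\eps)=\beta(\xi,c)+\beta(\xi',v)+\eps\beta(\xi',c)
\]
on $C\oplus V_\xi$. By (2), the rank of the right hand side at $\eps=0$ is the codimension of $V_\xi\cap V_{\xi'}$. The rank is not smaller for small $\eps$.
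\end{proof}

By a \emph{pairing} we mean a bilinear map $b\colon A\times U\to W$ such that no nonzero element of one factor annihilates the other factor, and
\begin{equation}\label{eqPairing}
4\la b(\xi,x),b(\eta,z)\ra\leqslant|b(\xi,z)+b(\eta,x)|^2\quad\mbox{for }\xi,\eta\in A,\ x,z\in U.
\end{equation}
This notion is symmetric in $A$ and $U$. By \eqref{eqSecond}, an admissible form satisfies \eqref{eqPairing} on $A\times V$ for every asymptotic subspace $A$. In particular, a reduced admissible form induces a pairing $A_\xi\times V/V_\xi\to W_\xi^\perp$.

\begin{lem}\label{lemPairing}
Let $b$ be a pairing. The following statements hold, and they remain true with $A$ and $U$ interchanged.
\begin{enumerate}
\item For generic $\xi$ the map $b(\xi,\cdot)$ is injective. Hence $\dim U\leqslant\dim W$.
\item Let $\dim U=\dim W$. Then there are decompositions $U=\bigoplus U_i$ and $W=\bigoplus W_i$, the second one orthogonal, isomorphisms $b_i\colon U_i\to W_i$, and pairwise non-proportional nonzero forms $w_i$ spanning $A^*$, such that $b(\xi,x)=w_i(\xi)b_i(x)$ for $x\in U_i$.
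\item If $\dim A+\dim U\geqslant\dim W+2$, then $b(\xi,x)=0$ for some nonzero $\xi$ and $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $b(\xi,\cdot)$ have the largest possible rank, and let $b(\xi,z)=0$. Replacing $z$ by $tz$ in \eqref{eqPairing}, we see that $b(\eta,z)\perp b(\xi,U)$ for all $\eta$. On the other hand $b(\eta,z)\in b(\xi,U)$, since otherwise $\xi+\eps\eta$ would have larger rank. Hence $z=0$.

(2) Fix $\xi$ such that $b(\xi,\cdot)$ is invertible, and put $L=L_\eta=b(\eta,\cdot)b(\xi,\cdot)^{-1}$. Then
\begin{equation}\label{eqSym}
4\la p,Lq\ra\leqslant|q+Lp|^2\quad\mbox{for all }p,q.
\end{equation}
The choice $q=2L^*p-Lp$ gives $|L^*p|^2\leqslant\la L^*p,Lp\ra$. Summing over an orthonormal basis, we get $L=L^*$. The same argument with $\xi$ replaced by a generic $\eta'$ shows that $L_\eta L_{\eta'}^{-1}$ is symmetric. Hence the operators $L_\eta$ commute. Let $W_i$ be their joint eigenspaces and $w_i(\eta)$ the eigenvalues. The forms $w_i$ are distinct and $w_i(\xi)=1$, so no two of them are proportional.

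(3) The components of $b$ have a common zero $(\xi_1+i\xi_2,\,x_1+ix_2)$ in the product of complex projective spaces. We may assume that $\xi_1\neq0$ and $x_1\neq0$. We have $b(\xi_1,x_1)=b(\xi_2,x_2)$ and $b(\xi_1,x_2)+b(\xi_2,x_1)=0$. So \eqref{eqPairing} gives $b(\xi_1,x_1)=0$.
\end{proof}

\begin{rem}\label{remRankOne}
Let $\beta$ be reduced and admissible. If a nonzero asymptotic subspace $A$ satisfies $\beta(A,V)\subset W'$, then $\dim A\leqslant\dim W'$. In the case of equality, Lemma \ref{lemPairing}(2) gives a basis $\xi_i$ of $A$ and an orthonormal basis $e_i$ of $W'$ with $\beta(\xi_i,V)=\Ro e_i$. In particular, there are asymptotic vectors of rank one.

If moreover $W'=W$, then there is also a full vector. Indeed, Lemma \ref{lemBasic}(2) gives $\beta=\sum u_iv_ie_i$, where $\ker u_i=V_{\xi_i}$ and the forms $v_i$ restrict to a basis of $A^*$. A generic vector of $\bigcap\ker v_i$ is full.
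\end{rem}

In the rest of this section $\beta$ is reduced and admissible. Choose an asymptotic vector $\xi$ of the largest possible rank (it may be zero), and put
\[
r=\rk\xi,\quad a=\dim A_\xi,\quad m'=\dim W_\xi,\quad d=m-m',\quad k'=\dim V_\xi/A_\xi .
\]
By Lemma \ref{lemBasic}(4), every asymptotic vector of $V_\xi$ lies in $A_\xi$. So $k'\leqslant m'$ by Lemma \ref{lemBasic}(1). Lemma \ref{lemPairing}(1) gives $a,r\leqslant d$. Since $k=r+a+k'$, we have
\begin{equation}\label{eqDefect}
\delta=(d-a)+(d-r)+(m'-k')+m',
\end{equation}
where all four summands are nonnegative. In particular $\delta\geqslant0$. This is the estimate of Florit.

\begin{con}\label{conBlocks}
Assume that $r=d$ and $k'=m'$. Lemma \ref{lemPairing}(2) gives \emph{blocks} $W_\xi^\perp=W_1\oplus\cdots\oplus W_s$, a decomposition $V/V_\xi=\bigoplus U_i$, and \emph{weights} $w_i\in A_\xi^*$. We have $s\geqslant a$ and
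\begin{equation}\label{eqBlocks}
\delta=\sum(\dim W_i-1)+(s-a)+m' .
\end{equation}
Let $V_i\subset V$ be the preimage of $U_i$, and let $\eta_i$ be a generic vector of $\ker w_i$. Then $w_l(\eta_i)\neq0$ for all $l\neq i$. Hence $V_{\eta_i}=V_i$, and Lemma \ref{lemBasic}(2) gives $W_{\eta_i}=W_i\oplus W_\xi$.

Suppose that the block $W_i=\Ro e_i$ is a line, with $|e_i|=1$. We claim that there is an asymptotic vector $y_i\in V_i$ such that
\begin{equation}\label{eqSwitch}
W_\xi\subset W_{y_i}\quad\mbox{and}\quad 0\neq\beta(\xi,y_i)\in\Ro e_i .
\end{equation}
On $V_i$ we have $\la\beta,e_i\ra=u_iv_i$, where $\ker u_i=V_\xi$ and the restriction of $v_i$ to $A_\xi$ is a nonzero multiple of $w_i$. On $\ker v_i/\ker w_i$ the form $\beta$ takes values in $W_\xi$, and this space has dimension $m'+1$. So there is an asymptotic vector $y_i\in\ker v_i$ which is not in $\ker w_i$. It does not lie in $A_\xi$, hence it does not lie in $V_\xi$. This gives the second condition in \eqref{eqSwitch}.

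The vector $\eta_i$ has rank $d-1$. By Lemma \ref{lemBasic}(4) and the maximality of $r$, the map $\beta(y_i,\cdot)$ has rank one on $V_i$. So it vanishes on $\ker v_i$. The values of $\beta$ on $V_\xi\cap\ker v_i$ span $W_\xi$, which gives the first condition.
\end{con}

\begin{defin}
A plane $P\subset V$ is a \emph{summand} with direction $e$, where $|e|=1$, if $\beta(P,V)=\Ro e$ and $\la\beta,e\ra=uv$ for linear forms $u,v$ which restrict to a basis of $P^*$. In this case $\beta$ is the direct sum of $uve$ on $P$ and a form on $\ker u\cap\ker v$ with values in $e^\perp$.
\end{defin}

\begin{lem}\label{lemSummands}
If $a=r=d$ and $k'=m'$, then $\beta$ is the direct sum of $d$ summands and a form on an $m'$-dimensional space with values spanning $W_\xi$. In particular, a form of defect zero is a direct sum of $m$ summands.
\end{lem}

\begin{proof}
All blocks are lines, and the weights form a basis of $A_\xi^*$. The dual basis $\xi_l$ consists of vectors of rank one. By Lemma \ref{lemBasic}(2) we have $\la\beta,e_l\ra=u_lv_l$ on the whole of $V$, where $\ker u_l=V_{\xi_l}$. Here $v_l(\xi_i)\neq0$ only for $i=l$, and $u_l(y_i)=0$ for $l\neq i$.

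Add to $y_i$ a combination of the vectors $\xi_l$, $l\neq i$, so that $v_l(y_i)=0$ for all $l\neq i$. By \eqref{eqSwitch} and Lemma \ref{lemBasic}(2) we have $\beta(y_i,V)\perp W_\xi$, both before and after this change. Hence $\xi_i$ and $y_i$ span a summand with direction $e_i$.
\end{proof}

The next notion is the one which will produce parallel vector fields.

\begin{defin}
An ordered pair $(Y,E)$ of vectors of $W$ is \emph{separated} if there are asymptotic vectors $y,y'$ such that $Y\in W_y\cap W_{y'}$ and $\beta(y,y')=E$. A unit vector $e$ is \emph{isolated} if $e^\perp$ is spanned by vectors $Y$ such that $(Y,e)$ or $(e,Y)$ is separated.
\end{defin}

If the values of $\beta$ span $W$, then the direction $e$ of a summand is isolated. Indeed, take $y$ and $y'$ on the two asymptotic lines of the summand. Then $W_y=W_{y'}=e^\perp$.

\begin{lem}\label{lemFull}
Let $\delta\leqslant2$, let $\xi$ be full, and let $W_i=\Ro e_i$ be a block of $A=A_\xi=V_\xi$. Then $V_i=A+A'$, where $A'$ is the kernel of another full vector and $\Ro e_i$ is also a block of $A'$. The vector $e_i$ is isolated.
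\end{lem}

\begin{proof}
On $V_i$ we have $\beta=u_iv_ie_i$. Put $A'=\ker v_i\subset V_i$. The vector $\eta_i+\eps y_i$ is full with kernel $A'$, so $A'$ has its own blocks $W'_p$ and weights $w'_p$. Since $\eta_i\in A'$ and $\beta(\eta_i,V)=e_i^\perp$, the line $\Ro e_i$ is one of these blocks. Its weight is proportional to $u_i$.

Let us show that $\beta_i=\la\beta,e_i\ra$ has rank two on the whole of $V$. The null space of $\beta_i$ on $V_i$ is $\ker w_i$, and it lies in the null space of $\beta_i$ on $V$. So there is a complement $C$ to $V_i$ with $\beta_i(V_i,C)=0$. The map $\beta(\eta_i,\cdot)\colon C\to e_i^\perp$ is an isomorphism. For $y\in V_i$ write $\beta(y,\cdot)=L_y\beta(\eta_i,\cdot)$ on $C$, where $L_y$ is an operator on $e_i^\perp$. For $x,z\in C$ put $p=\beta(\eta_i,x)$ and $q=\beta(\eta_i,z)$. Then \eqref{eqSecond} reads
\[
|q+L_yp|^2-4\la p,L_yq\ra\geqslant\beta_i(x,x)\,\beta_i(y,y).
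\]
For $y\in A\cup A'$ this is \eqref{eqSym}, so $L_y$ is symmetric. By linearity $L_y$ is symmetric for all $y\in V_i$. For $q=L_yp$ the left hand side vanishes, while $\beta_i(y,y)$ takes both signs. Hence $\beta_i$ vanishes on $C$, as claimed.

This applies to every block $\Ro e_l$ of $A$ which is a line. Thus $\la\beta,e_l\ra=u_lv_l$ on $V$, where $u_l$ vanishes on $V_i$ if $l\neq i$. For $y\in A'$ and $l\neq i$ the form $\la\beta(y,\cdot),e_l\ra$ is therefore a multiple of the fixed form $u_l$. Since the weights $w'_p$ are pairwise non-proportional, $e_l$ lies in a single block of $A'$.

We claim that every block $W_l$ of $A$ is spanned by its intersections with the blocks of $A'$. This has just been proved for lines. If there is only one block of larger dimension, the claim for it follows by taking the orthogonal complement. If there are two such blocks, then $s=a$ by \eqref{eqBlocks}. In that case each of them is the image $\beta(\eta,V)$ of some $\eta\in\ker w_i\subset A'$, so it is a sum of blocks of $A'$.

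Now let $Y\in W_l\cap W'_p$, where both blocks differ from $\Ro e_i$. Take generic vectors $y\in\ker w_l\subset A$ and $y'\in\ker w'_p\subset A'$. Then $W_y=W_l$ and $W_{y'}=W'_p$. Moreover $\beta(y,y')=\frac12v_i(y)u_i(y')e_i\neq0$. Hence $(Y,e_i)$ is separated, and such vectors $Y$ span $e_i^\perp$.
\end{proof}

\begin{prop}\label{propAlgebra}
Let $\beta$ be a reduced admissible form whose values span $W$. Assume that $\delta\leqslant2$ and $m\geqslant4$. Then either there is an isolated vector, or $m=4$ and there are asymptotic vectors $\xi_1,\xi_2$ of rank two such that $W_{\xi_1}$ and $W_{\xi_2}$ are orthogonal planes.
\end{prop}

\begin{proof}
Suppose there is a full vector. If some block is a line, we apply Lemma \ref{lemFull}. Otherwise \eqref{eqBlocks} shows that there are exactly two blocks, both of them planes, and the vectors $\eta_1,\eta_2$ give the second alternative. So we may assume that $\beta$ has no full vectors and no summands.

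\emph{Case 1: there is an asymptotic vector $\eta$ of rank one.} Let $\beta(\eta,V)=\Ro e$. Then $\la\beta,e\ra=uv$, where $\ker u=V_\eta$ and $v(\eta)\neq0$. Let $\beta'$ be the restriction of $\beta$ to $V'=\ker v$. It takes values in $e^\perp$. A nonzero null vector of $\beta'$ would span a summand together with $\eta$. So $\beta'$ is reduced, and its defect is $\delta-1\leqslant1$.

We mark the objects related to $\beta'$ with a prime. For an asymptotic vector $y\in V'$ there are two possibilities.
\begin{itemize}
\item If $u(y)\neq0$, then $\rk y=\rk'y+1$ and $V_y=V'_y$.
\item If $u(y)=0$, then $V_y=V'_y\oplus\Ro\eta$. In this case $e\in W_y$ unless $u$ vanishes on $V'_y$.
\end{itemize}
In both cases $W'_y\subset W_y$. Hence a pair separated for $\beta'$ is separated for $\beta$. By \eqref{eqDefect} and Remark \ref{remRankOne}, either $\beta'$ has a full vector, or Lemma \ref{lemSummands} applies to $\beta'$ with $m'=1$.

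Suppose $\beta'$ has a full vector. Since $m-1\geqslant3$, some block $\Ro e_i$ is a line by \eqref{eqBlocks}. The form $u$ vanishes on all full vectors of $\beta'$, because $\beta$ has none. So $u$ vanishes on the space $V_i=A+A'$ of Lemma \ref{lemFull}. As $u$ is nonzero on $V'$, it is nonzero on some $V_l$ with $l\neq i$. A generic $y\in\ker w_l\subset A$ then satisfies $e\in W_y$ and $v_i(y)\neq0$. In the same way we find $y'\in A'$ with $e\in W_{y'}$ and $u_i(y')\neq0$. Hence $(e,e_i)$ is separated. Since $e_i$ is isolated for $\beta'$, it is isolated for $\beta$.

Suppose $\beta'$ is the direct sum of a nonzero form on a line and $m-2\geqslant2$ summands $P_i$ with directions $e_i$. The form $u$ is nonzero on each $P_i$, since otherwise $P_i$ would be a summand of $\beta$. Choose an asymptotic vector $y_i\in P_i$ with $u(y_i)\neq0$. Then $W_{y_i}=\{e,e_i\}^\perp$, and $\beta(\eta,y_i)$ is a nonzero multiple of $e$.

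We also have $W_\eta=e^\perp$. Indeed, a nonzero scalar component of $\beta'$ which vanishes on $V'\cap\ker u$ is divisible by $u$. It then has rank at most two, so it involves only one term of the direct sum. This is impossible, since $u$ is nonzero on both $P_1$ and $P_2$. Therefore $(Y,e)$ is separated whenever $Y\perp e,e_i$. Taking $i=1,2$, we see that $e$ is isolated.

\emph{Case 2: there are no asymptotic vectors of rank one.} Take $\xi$ of the largest rank. By \eqref{eqDefect} we have $d\geqslant2$, so Remark \ref{remRankOne} gives $a<d$. Since $\xi$ is not full, \eqref{eqDefect} leaves two possibilities.

The first is $m'=k'=1$, $r=d$ and $a=d-1$. If $s=a$, then some block is a line because $d\geqslant3$, and the independence of the weights gives a vector of rank one. So $s=d$ and all blocks are lines. By \eqref{eqSwitch}, a unit vector of $W_\xi$ is isolated.

The second is $m'=0$ and $a=r=m-1$. We show that it does not occur. Put $A=V_\xi=A_\xi$ and $U=V/A$. We claim that for every nonzero $\eta\in A$ with $V_\eta\neq A$,
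\begin{equation}\label{eqThree}
\dim W_\eta=\dim A/A_\eta=\dim V_\eta/A .
\end{equation}
Note that $A_\eta\subset A$, because $\xi\in V_\eta$. So $\beta$ induces a pairing $A/A_\eta\times V_\eta/A\to W_\eta$, and the last two numbers in \eqref{eqThree} are at most $m_1=\dim W_\eta$. By Remark \ref{remRankOne} we have $\dim A_\eta<m-m_1$. Hence $\dim A/A_\eta=m_1$. By the same remark, the reduced form on $V_\eta/A_\eta$ has a full vector $\eta'$. The vector $\eta+\eps\eta'$ has rank $\rk\eta+m_1\leqslant m-1$. Hence $m_1\leqslant\dim V_\eta/A$, which proves \eqref{eqThree}.

Since $2m-2\geqslant m+2$, such vectors $\eta$ exist by Lemma \ref{lemPairing}(3). Choose one of the largest rank. By \eqref{eqThree} and Lemma \ref{lemPairing}(2), some $\eta'\in A$ has rank one on $V_\eta$. If $m_1\geqslant2$, then $\eta+\eps\eta'$ contradicts our choice. So $W_\eta=\Ro e$ is a line, and $A_\eta$ is a hyperplane in $A$ with $\beta(A_\eta,V)\perp e$. It follows that
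\[
U'=\{x\in U\mid\beta(A,x)\perp e\}
\]
is a hyperplane complementary to the line $V_\eta/A$.

A nonzero vector of $A$ annihilating $U'$ would have rank one. So $\beta$ induces a pairing $A\times U'\to e^\perp$, and $\dim A=\dim e^\perp$. By Lemma \ref{lemPairing}(2) we have $A=\bigoplus A^p$ and $e^\perp=\bigoplus W^p$, with pairwise non-proportional weights $u_p$ on $U'$. A nonzero vector of $A^p\cap A_\eta$ would have rank one, so every $A^p$ is a line. Let $\zeta$ span $A^1$. It has rank two, hence $V_\zeta/A=\ker u_1$, and this space has dimension $m-3\geqslant1$. But $W_\zeta$ contains the $m-2$ lines $W^p$ with $p\neq1$. This contradicts \eqref{eqThree}.
\end{proof}

\section{Local structure of the orbit space}\label{secLocal}

In this section $M$ need not be closed, and the metric is only assumed smooth.

\begin{thm}\label{thmLocal}
Assume that $\delta\leqslant2$. Then every nonempty open subset of $M$ contains a nonempty open set $\Omega$ of points with trivial stabilizers for which one of the following holds.
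\begin{enumerate}
\item $\Omega$ carries a nonzero parallel vector field.
\item $\delta\geqslant0$ and $m\leqslant3$.
\item $\delta\geqslant0$ and the image of $\Omega$ in $B$ carries a nonzero parallel vector field.
\item $\delta\geqslant0$, $m=4$, and the image of $\Omega$ in $B$ is a Riemannian product of two surfaces.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{eqGauss}, the form $\beta\colon\ft\times\ft\to H$ is admissible at every point. In an invariant orthonormal frame of $H$ it becomes a smooth map from an open subset of $B$ to a fixed space of forms.

All conditions and choices below are semialgebraic in the form. A semialgebraic choice can be made smooth on each piece of a finite partition into submanifolds \cite{BCR}, and the preimage of one of the pieces has nonempty interior. So, shrinking $\Omega$, we may assume that the same alternative holds at all points, that all ranks are constant, and that all chosen vectors are smooth and invariant.

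Let $H_1\subset H$ be the span of the values of $\beta$, and let $H_2$ be its orthogonal complement in $H$.

\begin{lem}\label{lemNull}
If $\beta$ is not reduced, then (1) holds.
\end{lem}

\begin{proof}
Let $\mathfrak n\neq0$ be the null space of $\beta$, and let $\xi,\eta$ be sections of $\mathfrak n$. For $y\in\ft$ we have $K(\xi,y)=0$. So $D_\xi\beta(y,y)=0$ by \eqref{eqCodazzi} and Remark \ref{remFlat}. Thus $D_\xi$ vanishes on $\ft\oplus H_1$ and is a skew endomorphism of $H_2$.

Differentiating $\beta(\xi,\eta)=0$, we get $h_{\xi,\eta}=0$. By \eqref{eqHess} and the Bianchi identity,
\[
R(X,\eta,Y,\xi)=-\la D_\xi X,D_\eta Y\ra,\qquad
R(X,Y,\eta,\xi)=\la D_\xi Y,D_\eta X\ra-\la D_\xi X,D_\eta Y\ra .
\]
Hence the coefficient of $t^2$ in $K(\xi+tX,\eta+tY)$ equals
\[
|D_\xi Y+D_\eta X|^2-4\la D_\xi X,D_\eta Y\ra .
\]
It is nonnegative, so the map $(\xi,X)\mapsto D_\xi X$ satisfies \eqref{eqPairing}.

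Suppose that at some point $D_\xi\neq0$ for all nonzero $\xi\in\mathfrak n$. Then $\dim H_2\geqslant2$. By Lemma \ref{lemPairing}(1), for generic $X\in H_2$ the map $\xi\mapsto D_\xi X$ embeds $\mathfrak n$ into $H_2\cap X^\perp$. Applying \eqref{eqDefect} to the form on $\ft/\mathfrak n$, we get
\[
k\leqslant2\dim H_1+\dim H_2-1\leqslant2m-3 ,
\]
which contradicts $\delta\leqslant 2$.

So the subspace $\{\xi\in\ft\mid D_\xi=0\}\subset\mathfrak n$ is nonzero at every point, and we may assume that its dimension is constant. Let $\xi$ be a section of it. By \eqref{eqHess} we have $K(\cdot,\xi)=0$, hence $R(\cdot,\xi)=0$. Differentiating $D_\xi=0$, we get $D_{X\xi}=0$. Therefore this subspace of $\ft$ is locally constant, and its elements are parallel fields.
\end{proof}

From now on $\beta$ is reduced. Then $\delta\geqslant0$ by \eqref{eqDefect}, and we may assume that $m\geqslant4$. The next lemma treats the situation which occurs in Construction \ref{conReduction}.

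\begin{lem}\label{lemTwisted}
If $H_1\neq H$, then (1) holds.
\end{lem}

\begin{proof}
As a form with values in $H_1$, the form $\beta$ has defect $\delta-2\dim H_2\geqslant0$. So $H_2=\Ro Z$ is a line and this defect is zero. By Lemma \ref{lemSummands}, $\ft$ is a direct sum of summands $P_i$, whose directions $e_i$ form an orthonormal basis of $H_1$.

For $x\in P_i$ and $y\in P_l$ with $l\neq i$ we have $K(x,y)=0$. So \eqref{eqCodazzi} gives $D_xe_l=0$. Also $D_xZ\perp\ft$, because $Z\perp H_1$. Hence $D_xZ\in\Ro e_i$. Since $\beta$ is nondegenerate on each $P_i$, there is a unique $z\in\ft$ with $D_x(Z+z)=0$ for all $x\in\ft$.

Let $\tau$ be the invariant unit field proportional to $Z+z$. It spans the common kernel of the operators $D_x$. Indeed, the horizontal part of a vector in this kernel is orthogonal to $H_1$, and the kernel contains no nonzero vertical vectors. We show that $C=\nabla\tau$ vanishes.

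For constant $x\in\ft$ we have $\la\beta(x,x),\tau\ra=0$. So \eqref{eqHess} and \eqref{eqDiff} give
\[
R(X,x,x,\tau)=-\la\beta(x,x),CX\ra .
\]
For $X=\tau$ the left hand side is nonnegative, while $\beta(x,x)$ takes all the values $\pm e_i$. Hence $C\tau\perp H_1$ and $K(\tau,x)=0$ for all $x\in\ft$. By Remark \ref{remFlat} the left hand side then vanishes for all $X$. So the image of $C$ lies in $H_1^\perp=\ft\oplus\Ro\tau$.

Differentiating $D_x\tau=0$, we get
\begin{equation}\label{eqTau}
R(X,x)\tau+D_xCX=0 .
\end{equation}
For $X=\tau$ the first term is zero. So $C\tau$ lies in the common kernel and is orthogonal to $\tau$, that is, $C\tau=0$. Also $Cx=D_x\tau=0$ for $x\in\ft$. Therefore $C^2=0$. The Riccati equation for the geodesic field $\tau$ gives
\[
\Ric(\tau,\tau)=-\tau(\tr C)-\tr C^2=0 .
\]
By Remark \ref{remFlat} we have $R(\cdot,\cdot)\tau=0$. Now \eqref{eqTau} shows that $CX$ lies in the common kernel for every $X$. Hence $C=0$.
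\end{proof}

It remains to consider the case $H_1=H$, where Proposition \ref{propAlgebra} applies. Let $y$ be an asymptotic section, and let $Y$ be a field with $Y\in W_y$ at every point. Then
\begin{equation}\label{eqFlatPair}
D_yY=0\quad\mbox{and}\quad K(y,Y)=0 .
\end{equation}
Indeed, for $x\in V_y$ we have $K(y,x)=0$, so \eqref{eqCodazzi} gives $D_y\beta(x,x)=0$. This is the first equality. By \eqref{eqHess}, \eqref{eqDiff} and Lemma \ref{lemBasic}(2), we then have $K(y,Y)=h_{y,y}(Y,Y)=-2\la\beta(Yy,y),Y\ra=0$.

\begin{lem}
If there is an isolated vector, then (3) holds.
\end{lem}

\begin{proof}
Let $(Y,E)$ be a separated pair of fields, with asymptotic sections $y,y'$ as in the definition. Put $z=y+y'$. By \eqref{eqFlatPair} and Remark \ref{remFlat} we have $D_zY=0$ and $R(Y,z)z=0$. So $h_{z,z}(\cdot,Y)=0$ by \eqref{eqHess}. Since $\beta(z,\ft)\perp Y$ and $\beta(z,z)=2E$, formula \eqref{eqDiff} gives $\la E,\nabla_XY\ra=0$ for all $X$. As $E\perp Y$, we also have $\la\nabla_XE,Y\ra=0$.

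Consequently, if $e$ is isolated, then the horizontal part of $\nabla_Xe$ vanishes. This means that $e$ projects to a parallel field on $B$.
\end{proof}

\begin{lem}
If the second alternative of Proposition \ref{propAlgebra} holds, then (4) holds.
\end{lem}

\begin{proof}
Let $\xi$ be one of $\xi_1,\xi_2$, so that $\beta(\xi,\ft)=W_\xi^\perp$. Let $X,Y$ be sections of $W_\xi$, and let $x\in\ft$ be constant. By \eqref{eqHess} and \eqref{eqFlatPair} we have $h_{\xi,x}(X,Y)=R(X,\xi,x,Y)$. This expression is symmetric in $X,Y$ and vanishes for $X=Y$, so it is zero. Now \eqref{eqDiff} gives
\begin{equation}\label{eqLeaf}
\la\beta(X\xi,x),Y\ra+\la\beta(\xi,x),\nabla_XY\ra=0 .
\end{equation}
For any horizontal $Z$ we have $h_{\xi,\xi}(X,Z)=-2\la\beta(X\xi,\xi),Z\ra$. By symmetry this equals $-2\la\beta(Z\xi,\xi),X\ra=0$. So $X\xi\in V_\xi$.

Taking $x\in V_\xi$ in \eqref{eqLeaf}, we conclude that $X\xi\in A_\xi$. By Lemma \ref{lemBasic}(2), the first term of \eqref{eqLeaf} then vanishes for all $x$. Hence the horizontal part of $\nabla_XY$ lies in $W_\xi$. So $W_{\xi_1}$ and $W_{\xi_2}$ project to complementary orthogonal totally geodesic foliations of $B$, and $B$ is locally their product.
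\end{proof}

This completes the proof of the theorem.
\end{proof}

\section{Actions without facets}\label{secGlobal}

Now let the metric be real analytic. Then the action and the fixed point components of its subgroups are analytic as well. The holonomy algebra of an analytic connection over a connected base is determined by any open subset \cite[Chapter II, Section 10]{KN}. So over a simply connected base, parallel sections and parallel subbundles extend from a connected open subset to the whole base.

\begin{prop}\label{propFacet}
Let $M$ be closed, simply connected and analytic. Then $\delta\geqslant0$. If $\delta\leqslant2$ and $m\geqslant4$, then the action has a facet.
\end{prop}

\begin{proof}
We may assume that $\delta\leqslant2$ and apply Theorem \ref{thmLocal}. In case (1) we would get a nonzero parallel field on $M$. It would be the gradient of a function without critical points, which is impossible. Hence $\delta\geqslant0$.

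Suppose that $m\geqslant4$ and there are no facets. By Remark \ref{remComplexity}, the complement of $M^\circ$ is a finite union of closed submanifolds of codimension at least $4$. So $M^\circ$ is simply connected and has finite intrinsic diameter. The Levi-Civita connections of the local orbit spaces pull back to an analytic connection on the bundle $H$ over $M^\circ$.

\emph{Case (3).} We get a parallel unit section $e$ of $H$ over $M^\circ$. The dual 1-form is closed, so $e$ is the gradient of a bounded function $f$ on $M^\circ$. This function is affine along horizontal geodesics in $M^\circ$.

A geodesic which is orthogonal to one orbit is orthogonal to all orbits that it meets. Let us count those which leave $M^\circ$. In the notation of Remark \ref{remComplexity}, the unit vectors orthogonal to the orbits at the points of a given stratum form a manifold of dimension $(n-2s)+(m+\kappa-1)$. Under the geodesic flow they sweep out a set of dimension at most
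\[
n+m-2s+\kappa\leqslant n+m-3 .
\]
The unit sphere bundle of $H$ has dimension $n+m-1$. So almost every horizontal geodesic stays in $M^\circ$ for all time. Choose such a geodesic which is not orthogonal to $e$. Then $f$ is unbounded along it, a contradiction.

\emph{Case (4).} Now $m=4$, and $H=E_1\oplus E_2$ is a sum of two parallel plane bundles over $M^\circ$. The local orbit spaces are products of surfaces, whose curvatures $K_1,K_2$ are nonnegative by O'Neill's formula.

We claim that $M^\circ=M$. Otherwise the slice theorem gives a point $p$ with one-dimensional stabilizer. The normal space to its orbit has dimension $5$, and there are no facets. So this space is $\Ro\oplus\Co^2$, where the circle acts on $\Co^2$ with two nonzero weights. This is the complexity one model in general position from \cite{Ayz}.

Rescale the metric at $p$ by factors tending to infinity. The local orbit spaces converge, smoothly on the regular part, to $\Ro\times\Co^2/S^1$. On a small regular ball we may pass to a subsequence along which $E_1,E_2$ converge to parallel plane fields. The space $\Co^2/S^1$ is the cone over $S^3/S^1$, and the latter has curvature greater than $1$. So the curvature operator of the limit has rank one, and its image corresponds to the tangent planes of the cross-sections of the cone. These planes must form one of the two parallel fields. But the cross-sections of a cone are not totally geodesic. This proves the claim.

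Thus $B$ is a closed orbifold and $M\to B$ is a principal orbibundle. Its Euler class defines a map $\ft^*\to H^2(B;\Ro)$, which is injective. Indeed, suppose that a nonzero component of the connection form has exact curvature. Subtracting a basic form from it, we get a closed 1-form on $M$ with a nonzero period along an orbit. This is impossible, since $M$ is simply connected. Hence $b_2(B)\geqslant k\geqslant6$.

On the other hand, $H^2(B;\Ro)$ is represented by harmonic forms \cite{Ba}. For a harmonic 2-form $\omega$ the Bochner formula reads
\[
\int_B\left(|\nabla\omega|^2+(K_1+K_2)|\omega_{12}|^2\right)=0 ,
\]
where $\omega_{12}$ is the component of $\omega$ in $E_1^*\otimes E_2^*$. So $\omega$ is parallel and $|\omega_{12}|$ is constant. The orbifold $B$ is not flat, since case (3) has been excluded. Therefore $\omega_{12}=0$ and $b_2(B)\leqslant2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
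By Proposition \ref{propFacet} we have $0\leqslant\delta\leqslant2$, so $k=\lfloor2n/3\rfloor$. In view of (A), it remains to find a stabilizer of dimension $m$. We use induction on $m$. If $m\leqslant3$, then $n=3m-\delta\leqslant9$ and (B) applies.

Let $m\geqslant4$. By Proposition \ref{propFacet} there is a facet $F$. It is closed, totally geodesic and invariant. The algebra $\ft$ induces on $F$ an abelian algebra $\ft_F$ of Killing fields, of dimension $k-1$. By (C) and the splitting theorem \cite{CG}, the universal cover of $F$ is a Riemannian product $F'\times\Ro^q$. Here $q\in\{0,1\}$, and $F'$ is closed, simply connected and analytic.

The projection of $\ft_F$ to the Killing fields of $F'$ has a kernel of dimension at most $q$, which consists of translations. The closure of the group generated by its image is a torus $T'$ of dimension $k'\geqslant k-1-q$. The defect of $T'$ on $F'$ equals
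\[
2(n-2-q)-3k'=(\delta-1+q)-3\bigl(k'-(k-1-q)\bigr).
\]
It is nonnegative by Proposition \ref{propFacet}, and $\delta-1+q\leqslant2$. Hence $k'=k-1-q$. So $\ft_F$ is the direct sum of the Lie algebra of $T'$ and the translations of $\Ro^q$.

The action of $T'$ has defect at most $2$, and its orbit space has dimension $m-1$. By induction it has a stabilizer of dimension $m-1$. Together with the circle which fixes $F$, this gives a stabilizer of dimension $m$ in $T$.
\end{proof}

Finally, we obtain a converse to Construction \ref{conReduction}.

\begin{cor}
Let $M$ be closed and analytic, with $m\geqslant1$ and $\delta\leqslant2$. Assume that there are no facets and that no nonzero element of $\ft$ is parallel. Then $\delta=2$, and the universal cover of $M$ is a Riemannian product $M'\times\Ro$, where $M'$ is diffeomorphic to $(S^3)^{m-1}$. The algebra $\ft$ is a hyperplane in the algebra generated by the translations of $\Ro$ and a torus of rank $2m-2$ acting on $M'$.
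\end{cor}

\begin{proof}
Write the universal cover as $M'\times\Ro^q$, where $M'$ is closed and simply connected. The lifted Killing fields are bounded, so their Euclidean components are translations. By assumption, $\ft$ then projects injectively to the Killing fields of $M'$. The resulting torus has defect $\delta'$ with $0\leqslant\delta'\leqslant\delta-2q$.

If $q=0$, the action on the finite cover $M'$ is isotropy-maximal by Theorem \ref{thmMain}. It then has a facet, and so does $M$. Hence $q=1$, $\delta=2$ and $\delta'=0$. So $\dim M'=3(m-1)$ and the torus has rank $2m-2$. By Theorem \ref{thmMain} and the list in \cite[Section 1]{DES}, $M'$ is a product of 3-spheres.
\end{proof}

\begin{rem}
For a smooth metric, Theorem \ref{thmLocal} describes an open dense subset of $M$. The alternative which holds may change from one part of this subset to another, and the parallel objects need not extend. This is the only reason why Theorem \ref{thmMain} is restricted to analytic metrics.
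\end{rem}

\end{document}
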